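\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\LL}{\mathbb L}
\newcommand{\MM}{\mathbb M}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dlog}{\operatorname{dlog}}

\begin{document}

\title[Rigidity of Galois groups]{Rigidity of Galois groups of non-archimedean fields}
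\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a field of mixed characteristic $(0,p)$, complete for a real valuation which need not be discrete. We prove that if $\cd_pK\geqslant 3$, then every isomorphism between the absolute Galois group $G_K$ and that of another such field comes from an isomorphism of fields. No ramification filtration is used, and the bound $3$ is sharp. More generally, every embedding of $G_K$ into the absolute Galois group of an arbitrary field comes from a unique place. This yields the list of all fields with absolute Galois group $G_K$. The results hold under a weaker and elementary condition on $K$, and they have pro-$p$ versions.
\end{abstract}
\maketitle

\section*{Introduction}

Throughout the paper $p$ is a prime number; $p=2$ is allowed.

\subsection{Non-archimedean fields}\label{S0.1}
By a \emph{non-archimedean field} we mean a field $K$ of characteristic $0$, complete for a real valuation $v$ with $v(p)=1$. The value group and the residue field are arbitrary, and finite extensions may have defect. Examples are $p$-adic fields, higher local fields of mixed characteristic, perfectoid fields of characteristic $0$, and the completed residue fields of Berkovich spaces over $\Q_p$. We ask when $K$ can be recovered from its absolute Galois group $G_K$.

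\begin{definition}
Let $\eta\geqslant0$. A pair $x,y\in K^*$ is \emph{$\eta$-independent} if for all $c_{ij}\in K$
$$v\Big(\sum_{0\leqslant i,j<p}c_{ij}^p\,x^iy^j\Big)\leqslant \eta+\min_{i,j}v(c_{ij}^p\,x^iy^j).$$
The field $K$ is \emph{doubly imperfect} if it contains an $\eta$-independent pair for every $\eta>0$.
\end{definition}

If the residue field $\tilde K$ and the value group $\Gamma$ satisfy $[\tilde K:\tilde K^p]\,(\Gamma:p\Gamma)\geqslant p^2$, there is a $0$-independent pair. This covers the $N$-dimensional local fields of mixed characteristic with $N\geqslant2$. It also covers the completion of $K_0(x,y)$ for the Gauss valuation, over any non-archimedean field $K_0$. But a doubly imperfect field may have perfect residue field and divisible value group, cf.\ Sect.\,\ref{S5.3}.

\subsection{Review of known results}\label{S0.2}
The Neukirch--Uchida theorem says that isomorphisms between absolute Galois groups of global fields come from isomorphisms of the fields. Its non-archimedean analogue fails in two familiar situations. There are non-isomorphic finite extensions of $\Q_p$ with isomorphic absolute Galois groups \cite{JR}. A perfectoid field has the same absolute Galois group as its tilt, which has characteristic $p$ \cite{Sch}.

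For this reason the local analogue of the Grothendieck conjecture is usually stated for Galois groups equipped with a ramification filtration. In that form it was proved by Mochizuki for $p$-adic fields \cite{Mo} and by Abrashkin for local fields of characteristic $p$ \cite{Ab1,Ab4}. Abrashkin also treated higher local fields, using a filtration attached to a choice of subfields of constants and some topological conditions \cite{Ab2,Ab3}. In \cite{Ab5} he described the quotient of period $p$ and nilpotent class $<p$ of the Galois group of a higher local field, and named the conjecture for all higher local fields as a goal. That paper is our starting point.

Without a filtration, Murotani \cite{Mu} recovered a number of invariants of higher local fields, and the isomorphism class for certain types of them. Efrat \cite{Ef} and Koenigsmann \cite{Ko} proved that a field with the Galois group of a $p$-adic field is $p$-adically closed, cf.\ also \cite{GKS}. These results concern discretely valued fields and make essential use of tame ramification. A general non-archimedean field may have no tame extensions at all.

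\subsection{Main results}\label{S0.3}
We prove in Theorem \ref{T1.4} that
\begin{center}
\emph{a non-archimedean field with $\cd_pK\geqslant3$ is doubly imperfect.}
\end{center}
So the following three theorems apply to every such field.

\begin{Main}\label{TA}
Let $K$ and $K'$ be non-archimedean fields, and let $K$ be doubly imperfect. Then the natural map
$$\Isom(K',K)\longrightarrow \Isom(G_K,G_{K'})/\operatorname{Inn}(G_{K'})$$
is bijective. If both fields contain $\mu_p$, the same holds for the maximal pro-$p$ quotients of $G_K$ and $G_{K'}$.
\end{Main}

\begin{Main}\label{TB}
Let $K$ be doubly imperfect and let $F$ be any field. Then $G_F\simeq G_K$ if and only if $F$ has a henselian valuation (possibly trivial) with divisible value group, whose residue field is isomorphic to a dense and relatively algebraically closed subfield of $K$.
\end{Main}

Both follow from a more precise statement. Call a Galois extension $\Omega/E$ \emph{$p$-closed} if $\Omega$ contains the $p$-th roots of unity of $E_{sep}$ and has no cyclic extension of degree $p$.

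\begin{Main}\label{TC}
Let $K$ be doubly imperfect, let $F$ be any field, and let $\Omega/K$ and $\Omega'/F$ be $p$-closed. For every continuous injective homomorphism $\phi:\Gal(\Omega/K)\to\Gal(\Omega'/F)$ there is a unique place $\Sigma:\Omega'\to\Omega\cup\{\infty\}$ such that
$$\Sigma\circ\phi(g)=g\circ\Sigma\qquad\text{for all }g\in\Gal(\Omega/K).$$
The finite values of $\Sigma$ are dense in $\Omega$. If $\phi$ is bijective, its finite values on $F$ are dense in $K$.
\end{Main}

The proof goes as follows.

a) In Sect.\,\ref{S1} we attach a field $k$ of characteristic $p$ to an ultraproduct of non-archimedean fields. Double imperfection becomes the inequality $[k:k^p]\geqslant p^2$.

b) In Sect.\,\ref{S2} we show that a homomorphism $E^*\to k^*/k^{*p}$ which respects the vanishing of symbols comes from a place $E\to k\cup\{\infty\}$. Here $E$ has no given valuation.

c) In Sect.\,\ref{S3} we apply b) to arbitrary sequences of finite extensions of $K$. This recovers their valuation rings modulo $p^\delta$, where $\delta>0$ does not depend on the extension.

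d) In Sect.\,\ref{S4} this uniformity gives the tilt of $\widehat\Omega$ with its Galois action. A study of roots of unity then singles out the untilt.

e) In Sect.\,\ref{S5} we deduce Theorems \ref{TA} and \ref{TB} and give an example.

\subsection{Final remarks}\label{S0.4}
a) The bound $\cd_pK\geqslant3$ cannot be lowered, because $p$-adic fields have $\cd_p=2$. One may compare this with Mostow rigidity, with Demushkin groups in the role of surface groups.

b) Theorem \ref{TA} applies to the completion of every algebraic extension of a non-archimedean field. So if $H\subset G_K$ and $H'\subset G_{K'}$ are any closed subgroups with $\cd_pH\geqslant3$, then every isomorphism $H\simeq H'$ comes from an isomorphism of the completed algebraic closures. For higher local fields of mixed characteristic and dimension $\geqslant2$, neither the filtration nor the topological conditions of \cite{Ab3} are needed.

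c) The use of a coarsened valuation on an ultrapower is taken from Jahnke and Kartas \cite{JK}, who study the perfectoid case, where $k$ is perfect. The two factorizations of $x-y$ in Lemma \ref{L2.4} go back to Bogomolov and Tschinkel \cite{BT}. The idea of finding projective lines over $k^p$ by derivations appears in \cite{OAI}, for isomorphisms between function fields of characteristic $p$. Valuations are built from homomorphisms of multiplicative groups, in a different setting, in \cite{BRT}. For recent work on the cohomological dimension of henselian fields cf.\ \cite{ILM}. Our proofs do not depend on the results of these papers.

d) We do not decide whether double imperfection is necessary in Theorem \ref{TA}. Non-injective homomorphisms are not treated.

\subsection{Notation}\label{S0.5}
For a field $E$ put $E^*/p=E^*/E^{*p}$. For $x,y\in E^*$ write $x\perp y$ if $\{x,y\}=0$ in $K_2^M(E)/p$. Suppose $E$ contains a primitive $p$-th root of unity. Then $x\perp y$ holds iff $y$ is a norm from $E[T]/(T^p-x)$, and also iff the cup product of the Kummer characters of $x$ and $y$ vanishes \cite[Ch.\,4 and 7]{GS}.

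If $L$ carries a real valuation $v$, then $O_L$ is its valuation ring. For real $\gamma>0$, the notation $O_L/p^\gamma$ and congruences modulo $p^\gamma$ refer to the ideal $\{v\geqslant\gamma\}$. We use the Ax--Sen--Tate theorem \cite{Ax} in the following form: if $\Omega$ is a Galois extension of a non-archimedean field $L$, the invariants of $\Gal(\Omega/L)$ in $\widehat\Omega$ are equal to $L$.

\section{Ultraproducts and doubly imperfect fields}\label{S1}

\subsection{The field $k$}\label{S1.1}
Fix a non-principal ultrafilter on $\N$. Limits over $n$, and the words ``almost all $n$'', refer to it.

Let $(L_n)$ be a sequence of non-archimedean fields and let $\LL$ be its ultraproduct. For $x=(x_n)\in\LL$ put $w(x)=\lim v(x_n)\in[-\infty,\infty]$. Then $O_w=\{w\geqslant0\}$ is a valuation ring of $\LL$ with maximal ideal $\mathfrak m_w=\{w>0\}$. Its residue field $k$ has characteristic $p$. We denote the residue place by $\res$, or by $x\mapsto\bar x$. The ultraproduct of the rings $O_{L_n}$ lies between $\mathfrak m_w$ and $O_w$. Hence it equals $\res^{-1}(\bar O)$ for a valuation ring $\bar O$ of $k$.

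Call $(L_n)$ \emph{dense} if there are positive $\gamma_n\in v(L_n^*)$ with $\lim\gamma_n=0$. Then $\LL^*=\LL^{*q}\,O_w^*$ for every $q\geqslant1$. So there is a surjective homomorphism
$$\LL^*/p\longrightarrow k^*/p,\qquad x\mapsto[x],$$
where $[c^pu]$ is the class of $\bar u$ for $u\in O_w^*$. We also write $[\xi]$ for the class of $\xi\in k^*$.

For a non-archimedean field $L$, define the \emph{level} of $z\in L^*/p$ by
$$\ell(z)=\sup_{c\in L^*}\min\big(1,v(c^pz-1)\big)\in[0,1].$$
We have $\ell(zz')\geqslant\min(\ell(z),\ell(z'))$, and $\ell(z^b)=\ell(z)$ if $p\nmid b$. For a dense sequence and $x\in\LL^*$,
\begin{equation}\label{E1.1}
[x]=1\iff\lim\ell(x_n)>0 .
\end{equation}

\subsection{Independent elements}\label{S1.2}

\begin{Lem}\label{L1.1}
{\rm a)} For a dense sequence, $[k:k^p]\geqslant p^2$ iff almost all $L_n$ contain $\eta_n$-independent pairs with $\lim\eta_n=0$.

{\rm b)} A discretely valued non-archimedean field is doubly imperfect iff its residue field is imperfect.

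{\rm c)} If $L/K$ is finite, then $L$ is doubly imperfect iff $K$ is.
\end{Lem}

\begin{proof}
a) Multiplication by $p$-th powers preserves $\eta$-independence, so it suffices to consider pairs $x,y\in O_w^*$. The residues $\bar x,\bar y$ are $p$-independent iff $w(\sum c_{ij}^px^iy^j)=0$ whenever $\min w(c_{ij})=0$. Let $\eta_n\in[0,\infty]$ be the least constant for which $x_n,y_n$ are $\eta_n$-independent. The coefficients $c_{ij}$ can be chosen separately in each factor. So the last condition means $\lim\eta_n=0$.

b) If the residue field is imperfect, take a uniformizer $\pi$ and a unit whose residue is not a $p$-th power. Suppose it is perfect. For any $x,y$, two of the $p^2$ monomials $x^iy^j$ have values congruent modulo $p\,v(\pi)\Z$. Their leading terms can be cancelled with coefficients which are $p$-th powers. This forces $\eta\geqslant v(\pi)$.

c) In the discrete case use b). Otherwise the constant sequences $(K)$ and $(L)$ are dense. They give a finite extension of the fields $k$, and $[k:k^p]$ is invariant under finite extensions. Now use a).
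\end{proof}

\begin{Lem}\label{L1.2}
Let $q>1$ be a power of $p$ and let $\eta>0$. There is $\eta_0>0$ with the following property. Suppose the value group of a non-archimedean field $L$ meets $(0,\eta_0)$, and $\theta$ satisfies $\theta^q\in L^*$ and $\ell(\theta^q)<\eta_0$. Then for all $c_i\in L$
$$v\Big(\sum_{0\leqslant i<q}c_i\theta^i\Big)\leqslant\eta+\min_iv(c_i\theta^i).$$
\end{Lem}

\begin{proof}
Otherwise take counterexamples with $\eta_0=1/n$ and pass to the ultraproducts of the fields $L_n$ and $L_n(\theta_n)$. After rescaling by elements of $\LL^*$ we have $w(\theta)=0$ and $\min w(c_i)=0$. By \eqref{E1.1}, $\bar\theta^{\,q}\notin k^p$. So $1,\bar\theta,\dots,\bar\theta^{\,q-1}$ are linearly independent over $k$. This contradicts $w(\sum c_i\theta^i)\geqslant\eta$.
\end{proof}

\subsection{Norms}\label{S1.3}

\begin{Lem}\label{L1.3}
Let $E$ contain a primitive $p$-th root of unity. Let $O$ be a valuation ring of $E$ with residue field $k_0$ of characteristic $p$, and let $x\in O^*$ with $\bar x\notin k_0^p$. Every $y\perp x$ has the form $c^pu$ with $c\in E^*$, $u\in O^*$ and $\bar u\in k_0^p(\bar x)$. Every non-zero element of $k_0^p(\bar x)$ occurs as such a residue $\bar u$.
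\end{Lem}

\begin{proof}
Up to a factor in $E^*$, a non-zero element of $E(x^{1/p})$ is $\sum_{i<p}c_ix^{i/p}$, with all $c_i\in O$ and some $c_i=1$. Its norm is congruent to $\sum c_i^px^i$ modulo $pO$. The residue of this sum is non-zero because $\bar x\notin k_0^p$.
\end{proof}

\subsection{Cohomological dimension}\label{S1.4}

\begin{Thm}\label{T1.4}
A non-archimedean field $K$ with $\cd_pK\geqslant3$ is doubly imperfect.
\end{Thm}

\begin{proof}
Suppose $K$ is not doubly imperfect. If $v$ is discrete, the residue field is perfect and $\cd_pK\leqslant2$ by \cite[II, \S4.3]{Se}. Assume $v$ is not discrete.

It suffices to show that $H^3(L,\Z/p)=0$ for all finite $L/K$ containing $\mu_p$, because then $H^3$ vanishes on a Sylow $p$-subgroup of $G_K$. By the norm residue isomorphism theorem \cite{Vo}, this group is $K_3^M(L)/p$. Let $\LL$ be the ultrapower of $L$. The vanishing of a symbol is witnessed by finitely many equations. So by \L o\'s's theorem it suffices to prove $K_3^M(\LL)/p=0$. By Lemma \ref{L1.1}, $[k:k^p]\leqslant p$.

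Put $\tau=p/(p-1)$ and $U^s=\{x: w(x-1)\geqslant s\}$. Then $U^s\subset\LL^{*p}$ for $s>\tau$. The Steinberg relation for $\frac{1-a}{1-ab}+\frac{a(1-b)}{1-ab}=1$ gives $\{1-a,1-b\}\in\{1-ab,\LL^*\}$. Hence
\begin{equation}\label{E1.2}
\{U^s,U^t\}\subset\{U^{s+t},\LL^*\}\qquad(s,t>0).
\end{equation}
We claim that modulo $p$ every symbol $\{x,y\}$ equals some $\{u,z\}$ with $u\in U^\tau$. Using the claim twice, we can write any symbol of length $3$ as $\{u,u',z'\}$ with $u,u'\in U^\tau$. This is zero by \eqref{E1.2}.

To prove the claim, note that $z\mapsto w(z-1)$ attains a maximum on every ultraproduct of non-empty sets: choose a nearly optimal element in each factor. So we may assume that $s=w(x-1)$ is maximal on $x\LL^{*p}$, that $x\in O_w^*$, and that $s<\tau$.

If $s=0$, put $a=x$ and $\theta=x^{1/p}$. If $s>0$, write $x=1+c^pa$ with $a\in O_w^*$, and put $\theta=(x^{1/p}-1)/c$. Since $w(pc)>s$, we have $w((1+cb)^p-1-c^pb^p)>s$ for $b\in O_w$. In both cases the maximality of $s$ gives $\bar a\notin k^p$, and $\bar\theta^{\,p}=\bar a$. Thus $\MM=\LL(\theta)$ has valuation ring $O_w[\theta]$ and residue field $k(\bar a^{1/p})=k^{1/p}$.

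A generator $g$ of $\Gal(\MM/\LL)$ satisfies $w(g\theta-\theta)=h$, where $h=(\tau-s)/p$. So $g-1$ raises $w$ by at least $h$. We have $\Tr\equiv(g-1)^{p-1}$ modulo $p\Z[g]$, and $(p-1)h\leqslant1$. Therefore $w(\Tr z)\geqslant(p-1)h$ for $z\in O_w[\theta]$. Moreover, $\overline{N(z)}=\bar z^{\,p}$ takes every value in $k$.

Choose $y\in O_w^*$ in its class modulo $N(\MM^*)$ so that $t=w(y-1)$ is maximal. By the last remark $t>0$. Suppose $t<\tau-s$. Write $y=1+e^pb$ with $b\in O_w^*$, and choose $z\in O_w[\theta]$ with $\bar z^{\,p}=\bar b$. The intermediate elementary symmetric functions of the conjugates of $z$ are traces. Hence
$$N(1+ez)=1+e^pN(z)+e\Tr z',\qquad z'\in O_w[\theta].$$
The last term has $w\geqslant t/p+(p-1)h>t$. Dividing $y$ by this norm increases $t$, a contradiction. So $s+t\geqslant\tau$. The claim follows, directly if $s=0$ and from \eqref{E1.2} if $s>0$.
\end{proof}

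\section{Construction of places}\label{S2}

\subsection{Statement and uniqueness}\label{S2.1}
In this section $k$ is any field of characteristic $p$ and $\PP=k^*/p$. We view the elements of $\PP$ as lines in the $k^p$-vector space $k$. The homomorphism $\dlog:\PP\to\Omega^1_k$ is injective.

For $X\in\PP\setminus\{1\}$ put $D(X)=k^p(X)^*/k^{*p}$. These are infinite subgroups of $\PP$, and any two of them coincide or meet trivially. Call $X,Y\ne1$ \emph{independent} if $D(X)\ne D(Y)$. Equivalently, $\dlog X$ and $\dlog Y$ are linearly independent over $k$.

Let $E$ be a field and $\psi:E^*\to\PP$ a homomorphism. A place $\sigma:E\to k\cup\{\infty\}$ \emph{represents} $\psi$ if there is $a\in\F_p^*$ such that $\psi(x)^a=[\sigma(x)]$ whenever $\sigma(x)\in k^*$.

\begin{Lem}\label{L2.1}
Suppose $\sigma$ represents $\psi$.

{\rm a)} If $\psi(x)\ne1$, then $\dlog\psi(1+x)=f\dlog\psi(x)$ for some $f\in k$, and $\sigma(x)=f/(1-f)$.

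{\rm b)} If $\sigma$ takes a value in $k\setminus k^p$, no other place represents $\psi$.
\end{Lem}

\begin{proof}
a) If $\sigma(x)=0$, then $\psi(1+x)=1$. If $\sigma(x)=\infty$, then $\psi(1+x)=\psi(x)$. Otherwise $\sigma(x)\notin k^p$, so $\sigma(1+x)\ne0$ and $f=\sigma(x)/(1+\sigma(x))$.

b) By a), $\psi$ determines $\sigma$ outside $\ker\psi$. Let $\sigma(u)\in k\setminus k^p$. For $z\in\ker\psi$ we have $\sigma(z)=\sigma(zu)/\sigma(u)$, and $u,zu\notin\ker\psi$.
\end{proof}

\begin{Thm}\label{T2.2}
Suppose $[k:k^p]\geqslant p^2$ and $E$ contains a primitive $p$-th root of unity. Let $\psi:E^*\to\PP$ be a surjective homomorphism such that
\begin{equation}\label{E2.1}
\{\psi(y):y\perp x\}=D(\psi(x))\qquad\text{whenever }\psi(x)\ne1 .
\end{equation}
Then $\psi$ is represented by a place which takes every value in $k$.
\end{Thm}

The proof occupies the rest of this section.

\subsection{The function $\rho$}\label{S2.2}
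Put $T=\ker\psi$. Since $x\perp-x$, the element $\psi(-1)$ lies in every $D(X)$. So $-1\in T$. For $x\in E^*\setminus T$, the Steinberg relation now gives $\psi(1+x)\in D(\psi(x))$. Define $f(x)\in k^p(\psi(x))$ and $\rho(x)\in k\cup\{\infty\}$ by
$$\dlog\psi(1+x)=f(x)\dlog\psi(x),\qquad\rho(x)=\frac{f(x)}{1-f(x)} .$$
Call $x\in E^*\setminus T$ \emph{proper} if $f(x)\ne0,1$, that is, if $\rho(x)\in k^*$.

\begin{Lem}\label{L2.3}
{\rm a)} Let $B$ be an alternating $\F_p$-bilinear map on $\PP$ which kills $(\psi(x),\psi(1+x))$ for all proper $x$. Then $B$ vanishes on every $D(X)\times D(X)$.

{\rm b)} There are $y_1,y_2\in E^*$ with $\psi(y_1),\psi(y_2)$ independent and $f(y_1),f(y_2)\notin\F_p$.
\end{Lem}

\begin{proof}
a) If $x\ne0,-1$ is not proper, then $\psi(x)=1$, or $\psi(1+x)$ equals $1$ or $\psi(x)$. So $B(\psi(x),\psi(y))$ factors through $K_2^M(E)/p$. Now use \eqref{E2.1}.

b) Fix one of the subgroups $D=D(X)$. The wedge product with values in $\Lambda^2\PP/\Lambda^2D$ does not vanish on any other $D(Y)$. By a), there is a proper $y$ with $\psi(y)\wedge\psi(1+y)\notin\Lambda^2D$. Then $\psi(y)\notin D$ and $f(y)\notin\F_p$. Apply this twice.
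\end{proof}

\begin{Lem}\label{L2.4}
There is $a\in\F_p^*$ such that for all proper $x$
$$[\rho(x)]=\psi(x)^a,\qquad[1+\rho(x)]=\psi(1+x)^a .$$
\end{Lem}

\begin{proof}
Let $x,y$ be proper, with $X=\psi(x)$ and $Y=\psi(y)$ independent. Put $\alpha=\dlog X$, $\beta=\dlog Y$, $f=f(x)$ and $g=f(y)$. Apply $\dlog\psi$ to
$$y-x=y\Big(1-\frac xy\Big)=(1+y)\Big(1-\frac{1+x}{1+y}\Big).$$
Neither $x/y$ nor $(1+x)/(1+y)$ lies in $T$. So
$$\beta+r(\alpha-\beta)=g\beta+s(f\alpha-g\beta)$$
with $r\in k^p(X/Y)$ and $s\in k$. Thus $r=sf$ and $1-r=g(1-s)$. This gives $s(g-f)=g-1\ne0$, and then
$$\frac{1-r}{r}=\frac{g(1-f)}{f(g-1)}=-\frac{\rho(y)}{\rho(x)} .$$
Hence $\rho(x)/\rho(y)\in k^p(X/Y)$.

Write $\dlog\rho(x)=c(x)\alpha$ and $\dlog\rho(y)=c(y)\beta$, where $c(x)\in k^p(X)$ and $c(y)\in k^p(Y)$. We have shown that $c(x)\alpha-c(y)\beta$ is a multiple of $\alpha-\beta$. Therefore
$$c(x)=c(y)\in k^p(X)\cap k^p(Y)=k^p .$$
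Define a $k^p$-linear operator $\partial$ on $k^p(X)$ by $dz=(\partial z)\alpha$. It acts on the line $X^i$ as multiplication by $i$, so its eigenvalues lie in $\F_p$. Hence $c(x)\in\F_p$. If $c(x)=0$, then $\rho(x)$ and $f(x)$ lie in $k^p$. In that case $f(x)$ is an eigenvalue of $\partial$, on the line $\psi(1+x)$, and so $f(x)\in\F_p$.

For the elements of Lemma \ref{L2.3}\,b) we conclude that $a:=c(y_1)=c(y_2)$ lies in $\F_p^*$. Every proper $x$ can be compared with $y_1$ or $y_2$, so $c(x)=a$. This is the first formula. The second follows from $\dlog(1+\rho(x))=f(x)\dlog\rho(x)$.
\end{proof}

Replacing $\psi$ by $\psi^a$ changes neither $\rho$ nor the hypotheses. From now on $a=1$.

\subsection{Sums and products}\label{S2.3}
Let $\psi(x)\ne\psi(y)$. There are vectors $\xi\in\psi(x)$ and $\eta\in\psi(y)$, not both zero, such that
\begin{equation}\label{E2.2}
\psi(x+y)=[\xi+\eta],\qquad\rho(x/y)=\xi/\eta .
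\end{equation}
If $x/y$ is proper, this is Lemma \ref{L2.4}. If $f(x/y)=0$, take $\xi=0$. If $f(x/y)=1$, take $\eta=0$. The first equality determines $(\xi,\eta)$ up to a factor in $k^{*p}$. In particular, $\rho(1/x)=1/\rho(x)$.

\begin{Lem}\label{L2.5}
If $\psi(x)$ and $\psi(y)$ are independent, then
$$\rho(x+y)=\rho(x)+\rho(y),\qquad\rho(xy)=\rho(x)\rho(y),$$
whenever the right-hand side is defined in $k\cup\{\infty\}$.
\end{Lem}

\begin{proof}
The sum of the lines $k^p$, $\psi(x)$, $\psi(y)$ is direct. Applying \eqref{E2.2} twice, we get $\psi(1+x+y)=[\lambda+\xi+\eta]$ with $\lambda\in k^p$, $\xi\in\psi(x)$, $\eta\in\psi(y)$. We can do this for each of the three ways of bracketing $1+x+y$. Comparing the results gives
$$\rho(x)=\frac\xi\lambda,\qquad\rho(y)=\frac\eta\lambda,\qquad\rho(x/y)=\frac\xi\eta,\qquad\rho(x+y)=\frac{\xi+\eta}\lambda,$$
where each formula holds unless it reads $0/0$.

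We deduce that $\rho(x+y)=\rho(x)+\rho(y)$ and $\rho(x/y)=\rho(x)/\rho(y)$ when the right-hand sides are defined. This is clear if $\lambda\ne0$. If $\lambda=0$ and $\xi\eta\ne0$, both right-hand sides are undefined. If $\lambda=\eta=0$, then $\rho(x)=\rho(x+y)=\rho(x/y)=\infty$. The case $\lambda=\xi=0$ is symmetric. For the product formula replace $y$ by $1/y$.
\end{proof}

\begin{Lem}\label{L2.6}
Every element of $\PP\setminus\{1\}$ is the image of a proper element.
\end{Lem}

\begin{proof}
Let $S$ be the set of these images. It is closed under inverses and under products of independent elements. Suppose $X,Y\in S$, $D(X)=D(Y)$ and $XY\ne1$. By Lemma \ref{L2.3}\,b) there is $U\in S\setminus D(X)$. Each of the pairs $(X,U)$, $(XU,Y)$, $(XUY,U^{-1})$ is independent, so $XY\in S$. Thus $S\cup\{1\}$ is a subgroup.

Let $\chi:\PP\to\F_p$ be a character which kills $S$. If $x$ is proper, so is $-1-x$, and hence $\psi(1+x)\in S$. By Lemma \ref{L2.3}\,a), for every character $\chi'$ the form $\chi\wedge\chi'$ vanishes on every $D(X)$. Since $\dim_{\F_p}D(X)\geqslant2$, the character $\chi$ kills every $D(X)$. So $\chi=0$.
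\end{proof}

\subsection{Proof of Theorem \ref{T2.2}}\label{S2.4}
By a \emph{generic} $u$ we mean a proper element such that $\psi(u)$ avoids finitely many cosets of subgroups $D(X)$. The cosets may depend on the elements chosen before. Generic elements exist by Lemma \ref{L2.6}, because $k$ is not a finite union of proper subspaces over the infinite field $k^p$.

Put $\sigma(0)=0$. For $z\in E^*$ put
$$\sigma(z)=\rho(zu)/\rho(u),$$
where $u$ is any proper element with $zu\notin T$. If $u'$ is generic, Lemma \ref{L2.5} gives $\rho(zu')=\rho(zu)\rho(u'/u)=\rho(zu)\rho(u')/\rho(u)$. So $\sigma(z)$ does not depend on $u$. Clearly $\sigma(1)=1$ and $\sigma(1/z)=1/\sigma(z)$. Taking $u$ generic shows that $\sigma=\rho$ outside $T$.

Let $z_1,z_2\in E^*$. Choose $u$ generic and then $u'$ generic, and apply Lemma \ref{L2.5} to the pairs $(z_1u,z_2u')$ and $(u,u')$. We get $\sigma(z_1z_2)=\sigma(z_1)\sigma(z_2)$ when the product is defined.

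If $\psi(z_1)\ne\psi(z_2)$, then $\psi(z_1u)$ and $\psi(z_2u)$ are independent for generic $u$. Hence $\sigma(z_1+z_2)=\sigma(z_1)+\sigma(z_2)$ when the sum is defined.

Suppose now that $\psi(z_1)=\psi(z_2)$ and that $\sigma(z_1),\sigma(z_2)$ are finite. Take $u$ generic. Then $\rho(z_1/u)$ is finite, so $\psi(z_1+u)\ne\psi(z_2)$ by \eqref{E2.2}. The previous case gives
$$\sigma(z_1+z_2)+\sigma(u)=\sigma(z_1+u+z_2)=\sigma(z_1)+\sigma(u)+\sigma(z_2).$$
So $\sigma$ is additive in this case too. Therefore $\sigma$ is a place. If $\sigma(z)\in k^*$, then $zu$ is proper, and Lemma \ref{L2.4} gives $[\sigma(z)]=\psi(z)$. Thus $\sigma$ represents $\psi$.

Let $k_0\subset k$ be the field of finite values of $\sigma$. Take a proper $x$ and any $\lambda\in k^p$, and put $\xi=\sigma(x)\notin k^p$. By \eqref{E2.1}, $[1+\lambda\xi]=\psi(y)$ for some $y\perp x$. Apply Lemma \ref{L1.3} to the valuation ring of $\sigma$. It gives $\mu\in k^{*p}$ with $\mu+\mu\lambda\xi\in k_0^p(\xi)$. Comparing coefficients of powers of $\xi$, we find $\mu,\mu\lambda\in k_0^p$. Hence $k^p=k_0^p$, and $k=k_0$. \qed

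\section{Approximate places}\label{S3}

\subsection{Kummer isomorphisms}\label{S3.1}
We turn to Theorem \ref{TC}. Replacing $F$ by the fixed field of the image of $\phi$, we may assume that $\phi$ is bijective. We identify the two Galois groups and call them $Q$. The letters $L,M$ denote finite extensions of $K$ in $\Omega$, and $L',M'$ denote the corresponding extensions of $F$ in $\Omega'$. Put $Q_L=\Gal(\Omega/L)$.

Both extensions are $p$-closed. So the inflation maps from $H^i(Q_L,\Z/p)$ to $H^i(L,\Z/p)$ and to $H^i(L',\Z/p)$ are bijective for $i=1$ and injective for $i=2$.

Apply Lemmas \ref{L1.1} and \ref{L1.3} to the dense sequence $K(\mu_p,p^{1/p^n})$. They show that one of these fields has a non-zero cup product. Hence $H^2(L',\Z/p)\ne0$ for some $L$, and so $\operatorname{char}F\ne p$. In particular, all elements of $\Omega$ and of $\Omega'$ are $p$-th powers.

Choose finite Galois extensions $K_1\subset K_2\subset\dots$ of $K$ in $\Omega$ with
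$$p^{1/p^n}\in K_n,\qquad\mu_{p^n}\subset K_n,\qquad\mu_{p^n}\subset K_n' .$$
Fix primitive $p$-th roots of unity in $K_1$ and $K_1'$. For $L\supset K_1$, Kummer theory gives an isomorphism
$$\kappa:L'^*/p\longrightarrow L^*/p$$
such that $x\perp y$ iff $\kappa(x)\perp\kappa(y)$. These isomorphisms commute with inclusions $L\subset M$. They commute with each element of $Q$ up to an exponent in $\F_p^*$.

Let $(L_n)$ be any sequence with $L_n\supset K_n$, and let $\LL'$ be the ultraproduct of the fields $L_n'$. The sequence is dense, and $[k:k^p]\geqslant p^2$ by Lemma \ref{L1.1}. Put
\begin{equation}\label{E3.1}
\psi:\LL'^*\longrightarrow k^*/p,\qquad\psi(x)=[(\kappa(x_n))_n].
\end{equation}
The relation $\perp$ is the solvability of a norm equation, so it commutes with ultraproducts. By Lemma \ref{L1.3}, $\psi$ satisfies the hypotheses of Theorem \ref{T2.2}.

\begin{definition}
Let $0<\epsilon\leqslant1$ and $L\supset K_1$. An \emph{$\epsilon$-place} of $L$ is a valuation ring $\cO$ of $L'$ together with a local homomorphism $s:\cO\to O_L/p^\epsilon$, for which there is $a\in\F_p^*$ with the following property. If $x\in\cO$ and $\xi\in O_L$ is a lift of $s(x)$, then
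\begin{equation}\label{E3.2}
v(\xi)\leqslant\epsilon/2\ \Longrightarrow\ \ell(\kappa(x)^a/\xi)\geqslant\epsilon/2 .
\end{equation}
\end{definition}

Condition \eqref{E3.2} does not depend on the lift. For $\delta\leqslant\epsilon$, an $\epsilon$-place reduces to a $\delta$-place. An element $g\in Q$ carries $\epsilon$-places of $L$ to $\epsilon$-places of $gL$.

\subsection{Existence}\label{S3.2}

\begin{Prop}\label{P3.1}
There are $\epsilon>0$ and $n_0$ such that every $L\supset K_{n_0}$ has a surjective $\epsilon$-place.
\end{Prop}

\begin{proof}
Otherwise choose, for each $n$, a field $L_n\supset K_n$ with no surjective $1/n$-place. By Theorem \ref{T2.2}, the map \eqref{E3.1} is represented by a place $\sigma$ onto $k$, with some exponent $a$. We first construct maps $S_n:L_n'\to L_n$ whose ultraproduct $S$ satisfies
\begin{equation}\label{E3.3}
\res S(x)=\sigma(x)\qquad\text{for all }x\in\LL' .
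\end{equation}

For $x\in L_n'\setminus\{0,-1\}$, let $R_n(x)$ be an element $\xi\in L_n\setminus\{0,-1\}$ for which
$$\min\Big(\ell\big(\kappa(x)^a/\xi\big),\ \ell\big(\kappa(1+x)^a/(1+\xi)\big)\Big)$$
is within $1/n$ of its supremum. Put $R_n(-1)=-1$, and let $R$ be the ultraproduct of these maps.

Let $x\in\LL'^*$ with $\psi(x)\ne1$. There is $\xi\in\LL$ such that
\begin{equation}\label{E3.4}
[\xi]=\psi(x)^a,\qquad[1+\xi]=\psi(1+x)^a .
\end{equation}
Indeed, if $\sigma(x)\in k^*$, take a lift of $\sigma(x)$. If $\sigma(x)=0$ or $\infty$, take any $\xi$ with $[\xi]=\psi(x)^a$ and with $w(\xi)>0$ or $w(\xi)<0$ respectively. By \eqref{E1.1} and the choice of $R_n$, the element $R(x)$ also satisfies \eqref{E3.4}. Now apply Lemma \ref{L2.1}\,a) to $\sigma$, and to the place $\res$, which represents $\xi\mapsto[\xi]$. We obtain $\res R(x)=\sigma(x)$.

Fix $u=(u_n)$ with $\sigma(u)\in k\setminus k^p$ and all $u_n\ne0$. Put $S_n(0)=0$, and for $x\ne0$ put
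$$S_n(x)=\begin{cases}R_n(x)&\text{if }\ell(\kappa(x))\leqslant\ell(\kappa(xu_n)),\\ R_n(xu_n)/R_n(u_n)&\text{otherwise.}\end{cases}$$
For $x\in\LL'^*$, at least one of $\psi(x)$ and $\psi(xu)$ is non-trivial. By \eqref{E1.1}, the rule selects a non-trivial one. This proves \eqref{E3.3}.

Put $\cO_n=S_n^{-1}(O_{L_n})$. By \eqref{E3.3}, the ultraproduct of these sets is the valuation ring $\sigma^{-1}(\bar O)$. So $\cO_n$ is a valuation ring for almost all $n$. We check that $S_n$ modulo $p^{1/n}$ is a surjective $1/n$-place for almost all $n$.

Suppose additivity fails for almost all $n$. Choose $x_n,y_n\in\cO_n$ with
$$v\big(S_n(x_n+y_n)-S_n(x_n)-S_n(y_n)\big)<1/n .$$
By \eqref{E3.3} we get $\sigma(x+y)\ne\sigma(x)+\sigma(y)$, which is absurd. The same argument proves that products and the unit are preserved. A sequence of elements outside the images would give an element of $\bar O$ which is not a value of $\sigma$. So the homomorphisms are surjective, and hence local. Finally, a sequence violating \eqref{E3.2} would give $x$ with $\sigma(x)\in k^*$ and $\psi(x)^a\ne[\sigma(x)]$.

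This contradicts the choice of the fields $L_n$.
\end{proof}

\subsection{Compatibility with field extensions}\label{S3.3}
Fix $\epsilon$ and $n_0$ as in Proposition \ref{P3.1}.

\begin{Prop}\label{P3.2}
There are $\delta\in(0,\epsilon]$ and $n_1\geqslant n_0$ with the following property. Let $K_{n_1}\subset L\subset M$, where $[M:L]$ is equal to $p$ or prime to $p$ (possibly $1$). Let $(\cO_1,s_1)$ be a surjective $\epsilon$-place of $L$, and let $(\cO_2,s_2)$ be any $\epsilon$-place of $M$. Then $\cO_2\cap L'=\cO_1$, and $s_2\equiv s_1$ modulo $p^\delta$ on $\cO_1$.
\end{Prop}

\begin{proof}
Otherwise, for all large $n$, choose a counterexample with $L_n\supset K_n$ and $\delta=1/n$. We obtain ultraproducts $\LL\subset\MM$ and residue fields $k_L\subset k_M$.

We claim that $k_L\not\subset k_M^p$. If almost all degrees are $p$, then $[k_M:k_L]\leqslant p<[k_L^{1/p}:k_L]$, and the claim follows. Suppose almost all degrees are prime to $p$. For $z\in L_n^*$ and $c\in M_n^*$ we have
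$$N(c^pz)=N(c)^pz^{[M_n:L_n]}.$$
The norm preserves congruence to $1$ modulo any $p^\gamma$. So $L_n^*/p\to M_n^*/p$ preserves levels. By \eqref{E1.1}, $k_L^*/p\to k_M^*/p$ is injective, and the claim follows again.

The ultraproduct of the maps $s_1$ gives a local homomorphism from the ultraproduct of the rings $\cO_1$ to $\bar O\subset k_L$. Localizing at its kernel, we obtain a place $\sigma_1:\LL'\to k_L\cup\{\infty\}$ onto $k_L$. Since the homomorphism is local, its domain is $\sigma_1^{-1}(\bar O)$. If $\sigma_1(x)\in k_L^*$, we can apply \eqref{E3.2} to $x$ or to $1/x$. This shows that $\sigma_1$ represents the map \eqref{E3.1} for $(L_n)$. In the same way the maps $s_2$ give a place $\sigma_2$, which represents the map \eqref{E3.1} for $(M_n)$.

So $\sigma_1$ and $\sigma_2|_{\LL'}$ represent the same homomorphism $\LL'^*\to k_M^*/p$. By the claim and Lemma \ref{L2.1}\,b), they are equal. Hence $\cO_2\cap L_n'=\cO_1$ for almost all $n$. The counterexamples must then provide elements $x_n\in\cO_1$ with $s_1(x_n)\not\equiv s_2(x_n)$ modulo $p^{1/n}$. This gives $\sigma_1(x)\ne\sigma_2(x)$, a contradiction.
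\end{proof}

\begin{Cor}\label{C3.3}
There are a $Q$-stable valuation ring $\cO$ of $\Omega'$ and a $Q$-equivariant homomorphism
$$s:\cO\longrightarrow O_\Omega/p^\delta$$
which restricts to a surjective $\delta$-place of every $L\supset K_{n_1}$. Every $\epsilon$-place of such an $L$ reduces to this restriction.
\end{Cor}

\begin{proof}
By Proposition \ref{P3.1} and the case $M=L$ of Proposition \ref{P3.2}, all $\epsilon$-places of $L$ have the same reduction modulo $p^\delta$. In particular, the family of these reductions is $Q$-equivariant.

Let $M/L$ be Galois. By Sylow's theorem, $M$ is reached from $L$ by one step of degree prime to $p$ followed by steps of degree $p$. Each step is compatible modulo $p^\delta$, with the same $\delta$. So the reductions for $L$ and $M$ are compatible. For general $L\subset M$, pass to a Galois closure. Now take the union over all $L$.
\end{proof}

\section{Passage to characteristic $0$}\label{S4}

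The field $C=\widehat\Omega$ is perfectoid, because all elements of $\Omega$ are $p$-th powers. We recall some standard facts \cite[\S3]{Sch}, \cite[\S3]{BMS}. For $0<\gamma\leqslant1$, the inverse limit of $O_C/p^\gamma$ along Frobenius is a perfect ring $O_C^\flat$ which does not depend on $\gamma$. For $e=(e_m)\in O_C^\flat$, the limit $e^\sharp=\lim_{m\to\infty}\tilde e_m^{\,p^m}$ does not depend on the lifts $\tilde e_m\in O_C$. The map $e\mapsto((e^{1/p^m})^\sharp)_m$ identifies $O_C^\flat$ multiplicatively with the set of compatible systems of $p$-power roots in $O_C$.

There is a canonical surjection $W(O_C^\flat)\to O_C$. If $\underline\zeta=(1,\zeta_p,\zeta_{p^2},\dots)$ is a compatible system of primitive roots of unity, its kernel is generated by the sum of Teichm\"uller representatives
\begin{equation}\label{E4.1}
1+[\underline\zeta^{1/p}]+\dots+[\underline\zeta^{1/p}]^{p-1},
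\end{equation}
cf.\ \cite[Example 3.16]{BMS}. So we must understand what $s$ does to roots of unity.

\subsection{Roots of unity}\label{S4.1}

\begin{Prop}\label{P4.1}
{\rm a)} For every $\zeta'\in\mu_{p^\infty}(\Omega')$, the element $s(\zeta')$ is congruent modulo $p^{\delta/2}$ to an element of $\mu_{p^\infty}(\Omega)$.

{\rm b)} For some $\zeta'\in\mu_{p^\infty}(\Omega')$ we have $s(\zeta')\not\equiv1$ modulo $p^{\delta/2}$.
\end{Prop}

\begin{proof}
a) Let $\zeta'$ have order $q>1$. Take $\eta_0\leqslant\delta/4$ as in Lemma \ref{L1.2}, for $\eta=\delta/4$. The field $k$ of the sequence $(K_n)$ is imperfect. So for some large $n$ the field $L=K_n$ has the following properties:

--- $L\supset K_{n_1}$, and both $L$ and $L'$ contain $\mu_q$;

--- the value group of $L$ meets $(0,\eta_0)$;

--- there is $\xi\in O_L$ with $v(\xi)<\eta_0$ and $\ell(\xi)<\eta_0$.

Choose $z\in\cO\cap L'$ with $s(z)=\xi$ modulo $p^\delta$. By \eqref{E3.2} for $\delta$, we have $\ell(\kappa(z))=\ell(\xi)$. In particular, $z\notin L'^{*p}$. Put $x=z^{1/q}$ and $M'=L'(x)$.

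The corresponding extension $M/L$ is cyclic of degree $q$, so $M=L(\theta)$ with $\theta^q\in L^*$. Comparing the subextensions of degree $p$, we see that $\theta^q$ and $\kappa(z)$ generate the same subgroup of $L^*/p$. Hence $\ell(\theta^q)<\eta_0$, and Lemma \ref{L1.2} applies to $\theta$.

Choose $g\in Q_L$ with $gx=\zeta'x$, and write $g\theta=\zeta\theta$. Lift $s(\zeta')$ to $\lambda\in O_L$, and lift $s(x)$ to $y=\sum_{i<q}c_i\theta^i\in O_M$, with $c_i\in L$. By equivariance,
$$gy-\lambda y=\sum_{i<q}(\zeta^i-\lambda)c_i\theta^i\equiv0\pmod{p^\delta}.$$
By Lemma \ref{L1.2}, every summand has valuation $\geqslant3\delta/4$. On the other hand $v(y)=v(\xi)/q<\delta/4$, so $v(c_i\theta^i)<\delta/4$ for some $i$. For this $i$ we get $\lambda\equiv\zeta^i$ modulo $p^{\delta/2}$.

b) Suppose the contrary. Take $L$, $\xi$, $z$ as above, and choose compatible roots $z^{1/p^m}\in\cO$. The elements $s(z^{1/p^{m+1}})$ modulo $p^{\delta/2}$, $m\geqslant0$, are then fixed by $Q_L$. They form an invariant element $e\in O_C^\flat$. By the Ax--Sen--Tate theorem, $e^\sharp\in L$. Since $(e^\sharp)^p\equiv\xi$ modulo $p^{\delta/2}$, we obtain $\ell(\xi)\geqslant\delta/2-v(\xi)>\delta/4$. This contradicts the choice of $\xi$.
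\end{proof}

\subsection{Existence of $\Sigma$}\label{S4.2}
Let $J=\ker s$. The maximal ideal of $\cO/J\simeq O_\Omega/p^\delta$ consists of nilpotents, so $\sqrt J$ is the maximal ideal of $\cO$. We have $p\in J$ and $\operatorname{char}F\ne p$, hence $\operatorname{char}F=0$.

By Proposition \ref{P4.1}\,b), some $\zeta'-1$ lies outside $J$. Therefore $J\subset(\zeta'-1)\cO$, and a power of $J$ is contained in $p\cO$. It follows that $\sqrt{p\cO}$ is the maximal ideal of $\cO$.

Put $\mathfrak q=\bigcap_mp^m\cO$. Then $\cO/\mathfrak q$ is a valuation ring of rank one. Let $C'$ be the completion of its fraction field. This is a non-archimedean field with an isometric action of $Q$. It is perfectoid, because all elements of $\Omega'$ are $p$-th powers. The surjection $O_{C'}/p=\cO/p\to O_C/p^\delta$ has nilpotent kernel. So it induces a $Q$-equivariant isomorphism
$$s^\flat:O_{C'}^\flat\longrightarrow O_C^\flat .$$

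Let $\underline\zeta'$ be a compatible system of primitive roots of unity in $\Omega'$. By Proposition \ref{P4.1}\,a), all components of $s^\flat(\underline\zeta')$ modulo $p^{\delta/2}$ have lifts in $\mu_{p^\infty}$. This group is closed in $C$. So $s^\flat(\underline\zeta')$ is a compatible system of $p$-power roots of unity. It is non-trivial because $s^\flat$ is injective.

After composing $s^\flat$ with a suitable power of Frobenius, we may assume that it takes $\underline\zeta'$ to a system $(1,\zeta_p,\dots)$ of primitive roots. The induced isomorphism of Witt rings then matches the elements \eqref{E4.1}. It therefore descends to a $Q$-equivariant isomorphism $O_{C'}\simeq O_C$.

Let $\Sigma$ be the place $\Omega'\to C'\cup\{\infty\}$ with valuation ring $\cO_{\mathfrak q}$, followed by $C'\simeq C$. It is equivariant, and its finite values form a dense subfield $\Omega_0$ of $C$. By the Ax--Sen--Tate theorem, $\Sigma(L')\subset L\cup\{\infty\}$ for every $L$. So $\Omega_0\subset\Omega$.

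Let $F_0\subset K$ be the field of finite values of $\Sigma$ on $F$, and let $K_0$ be its closure. The ring $\cO_{\mathfrak q}$ is $Q$-stable. Hence $\Omega_0/F_0$ is Galois and $Q$ maps onto its Galois group. Then $Q$ also maps onto $\Gal(K_0\Omega_0/K_0)$. Since $K_0\Omega_0$ is dense in $C$, the Ax--Sen--Tate theorem gives $K_0=C^Q=K$.

\subsection{Uniqueness of $\Sigma$}\label{S4.3}
Let $\Sigma_1:\Omega'\to\Omega\cup\{\infty\}$ be any equivariant place, and let $L\supset K_{n_1}$. Then $\Sigma_1(L')\subset L\cup\{\infty\}$. The place $\Sigma_1$ is injective on $\mu_p$, and it takes $p$-th roots of $x$ to $p$-th roots of $\Sigma_1(x)$. Comparing Kummer characters, we find $a\in\F_p^*$ such that
\begin{equation}\label{E4.2}
\kappa(x)^a=\Sigma_1(x)\ \text{ in }L^*/p\qquad(x\in L',\ \Sigma_1(x)\ne0,\infty).
\end{equation}
So the reduction of $\Sigma_1$ on $\Sigma_1^{-1}(O_\Omega)\cap L'$ is an $\epsilon$-place of $L$. By Corollary \ref{C3.3}, $\Sigma_1^{-1}(O_\Omega)=\cO$ and $\Sigma_1\equiv s$ modulo $p^\delta$.

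The same holds for $\Sigma$. Hence $\Sigma_1(x^{1/p^m})\equiv\Sigma(x^{1/p^m})$ modulo $p^\delta$ for all $x\in\cO$ and all $m$. Raise both sides to the power $p^m$ and let $m\to\infty$. We obtain $\Sigma_1=\Sigma$ on $\cO$, and therefore everywhere. Theorem \ref{TC} is proved. \qed

\section{Applications}\label{S5}

\subsection{Proof of Theorem \ref{TA}}\label{S5.1}
Let $\Omega$ and $\Omega'$ be the algebraic closures of $K$ and $F=K'$, or their maximal $p$-extensions in the pro-$p$ case. Suppose two isomorphisms $K'\to K$ give the same outer isomorphism. They extend to isomorphisms $\Omega'\to\Omega$ which induce the same $\phi$. These are equal by the uniqueness in Theorem \ref{TC}.

Conversely, let $\phi$ be an isomorphism, and keep the notation of Sect.\,\ref{S4}. Take $L\supset K_{n_1}$ with $L^*/p\ne1$. Suppose the valuation rings $\cO\cap L'$ and $O_{L'}$ are independent. By the approximation theorem \cite[\S2.4]{EP}, every $x\in L'^*$ is then a product $x_1x_2$ with $x_1\in1+p^3\cO$ and $x_2\in1+p^3O_{L'}$. Here $x_2$ is a $p$-th power in $L'$, and so is $x_1$ by \eqref{E4.2}. This contradicts $L'^*/p\ne1$.

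So the two rings are dependent. Since $O_{L'}$ has rank one, it contains $\cO\cap L'$. Its maximal ideal is a prime of $\cO\cap L'$ containing $p$. As $\sqrt{p\cO}$ is maximal, we get $\cO\cap L'=O_{L'}$.

Thus $\mathfrak q=0$, and $\Sigma$ is an isometric embedding. The field $\Sigma(K')$ is complete and dense in $K$, so it equals $K$. Finally $\Sigma(\Omega')=\Omega$, because $Q$ acts faithfully on $\Sigma(\Omega')$. \qed

\subsection{Proof of Theorem \ref{TB}}\label{S5.2}
Consider a henselian valuation on $F$ with residue field $F_0$ of characteristic $0$. The map $G_F\to G_{F_0}$ is surjective, and it is bijective iff the value group is divisible \cite[\S\S5.2--5.3]{EP}. If $F_0$ is dense and relatively algebraically closed in $K$, then $G_{F_0}\simeq G_K$ by Krasner's lemma. So the condition is sufficient.

Conversely, let $G_F\simeq G_K$. Apply Theorem \ref{TC} to the separable closures. The valuation ring of $\Sigma$ is $G_F$-stable, so its restriction to $F$ is henselian. Its residue field $F_0$ is dense in $K$. The field $\Omega_0$ is an algebraic closure of $F_0$, and $\Omega_0\cap K=\Omega_0^Q=F_0$. The group $Q$ acts faithfully on the dense subfield $\Omega_0$ of $\Omega$. Hence the value group is divisible. \qed

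\subsection{An example}\label{S5.3}
Choose $\pi_n\in\mathbb C_p$ with $v(\pi_n)=2^{-n}$ for $n\geqslant1$. Give the fields $E_n=\mathbb C_p(x_n,y_n)$ their Gauss valuations, and embed $E_n$ into $E_{n+1}$ by
$$x_n=x_{n+1}^p+\pi_nx_{n+1},\qquad y_n=y_{n+1}^p+\pi_ny_{n+1}.$$
Let $K$ be the completion of the union. Its value group is $\Q$, and its residue field is the perfect closure of $\overline{\F}_p(\bar x_1,\bar y_1)$.

Fix $n$ and put $\gamma=2^{1-n}$. For $m\geqslant n$ we have $v(\partial x_n/\partial x_m)<\gamma$, and likewise for $y$. So $D_1=x_n\partial/\partial x_n$ and $D_2=y_n\partial/\partial y_n$ extend to derivations of $K$ which lower valuations by at most $\gamma$. The operator
$$\big(1-(D_1-i)^{p-1}\big)\big(1-(D_2-j)^{p-1}\big)$$
lowers them by at most $\eta=2(p-1)\gamma$. Consider a sum $\sum c_{ij}^px_n^iy_n^j$ with $\min v(c_{ij})=0$. The operator sends it to its $(i,j)$-th term modulo $p^{1-\eta}$, provided $\eta<1$. Hence $x_n,y_n$ are $\eta$-independent for large $n$.

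Thus $K$ is doubly imperfect, and by Theorem \ref{TA} it is determined by $G_K$. If we take all $\pi_n=0$ instead, the value group and the residue field stay the same. But the field becomes perfectoid, and its Galois group is that of a field of characteristic $p$.

\end{document}
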